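\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.3cm]{geometry}

\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hess}{Hess}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}
\newtheorem*{que*}{Question}

\title{On the Brunn-Minkowski inequality in the presence of abnormal geodesics with applications to Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
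We prove that the geodesic Brunn-Minkowski inequality
\[
m(Z_t(A,B))^{1/n}\ge \beta_{1-t}(B,A)^{1/n}m(A)^{1/n}+\beta_t(A,B)^{1/n}m(B)^{1/n}
\]
holds on every Carnot group. Here $n$ is the topological dimension, $Z_t(A,B)$ is the set of $t$-intermediate points and $\beta_t$ is the distortion coefficient. More generally, it holds on every complete analytic sub-Riemannian manifold with a group of symmetries transverse to the distribution. Nothing is assumed about abnormal geodesics, which solves for these spaces a problem posed by Barilari and Rizzi \cite{BR}.

As consequences, we show that the measure contraction property is equivalent to a Brunn-Minkowski inequality with the same exponent, and we obtain the pointwise interpolation inequality for optimal transport and a Poincar\'e inequality on all Carnot groups of step two.
\end{abstract}

\section{Introduction}

For non-empty compact sets $A,B\subset\mb R^n$ and $t\in(0,1)$, the Brunn-Minkowski inequality reads
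\begin{equation}\label{clas}
\vol_n((1-t)A+tB)^{1/n}\ge(1-t)\vol_n(A)^{1/n}+t\vol_n(B)^{1/n}.
\end{equation}
Both sides have a meaning in a geodesic metric space $(M,d)$ with a measure $m$. The role of the Minkowski combination is played by
\[
Z_t(A,B)=\{z:\ d(x,z)=t\,d(x,y),\ d(z,y)=(1-t)d(x,y)\ \text{for some }x\in A,\ y\in B\}.
\]
The weight $t$ in \eqref{clas} is the $n$-th root of the Jacobian of $y\mapsto Z_t(x,y)$. On an $n$-dimensional manifold this Jacobian is called the distortion coefficient and is denoted by $\beta_t(x,y)$. If $\beta_t(A,B)$ stands for its infimum over $A\times B$, the analogue of \eqref{clas} is
\begin{equation}\label{BM}
m(Z_t(A,B))^{1/n}\ge \beta_{1-t}(B,A)^{1/n}m(A)^{1/n}+\beta_t(A,B)^{1/n}m(B)^{1/n}.
\end{equation}
For Riemannian manifolds this was proved by Cordero-Erausquin, McCann and Schmuckenschl\"ager \cite{CMS}, as a consequence of an interpolation inequality for optimal transport.

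In sub-Riemannian geometry the picture is different. Juillet \cite{J} showed that the Heisenberg groups satisfy no curvature-dimension condition. They do satisfy the measure contraction property $\mathrm{MCP}(0,N)$, that is,
\begin{equation}\label{MCP}
m(Z_t(x,B))\ge t^N m(B)\qquad\text{for all }x\in M,\ t\in(0,1)\text{ and compact }B\subset M,
\end{equation}
with $N=n+2$. Balogh, Krist\'aly and Sipos \cite{BKS1} then found that \eqref{BM} nevertheless holds in these groups. Barilari and Rizzi \cite{BR} extended this to all \emph{ideal} sub-Riemannian manifolds, meaning the complete ones in which no non-constant minimizing geodesic is abnormal. They also proved that on such manifolds \eqref{MCP} is equivalent to
\begin{equation}\label{BMN}
m(Z_t(A,B))^{1/n}\ge(1-t)^{N/n}m(A)^{1/n}+t^{N/n}m(B)^{1/n},
\end{equation}
and they posed the problem of including abnormal minimizers in the theory.

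Being ideal is a severe restriction. Among the free Carnot groups of step two, only the Heisenberg group has this property. Beyond the ideal case, the results known to us rely on a product structure. Carnot groups of corank one, treated in \cite{BKS2}, are products of an ideal group and a Euclidean space; see \cite{BR} and \cite{RY} for other products. On the other hand, Badreddine and Rifford \cite{BaR} proved \eqref{MCP}, with some finite $N$, for every Carnot group of step two. To our knowledge, the passage from \eqref{MCP} to \eqref{BMN} was open already for the free group of step two on three generators.

The proof in \cite{BR} differentiates Kantorovich potentials twice, using the semiconcavity of $d^2$ off the diagonal, see \cite{CR} and \cite{FR}. Semiconcavity may fail along abnormal geodesics. It does not help that such geodesics are rare, since an optimal transport can move all of its mass along them (Example \ref{ex1}).

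Throughout the paper $M$ is a connected real-analytic manifold of dimension $n$, equipped with an analytic bracket-generating distribution $\mc D$ and an analytic metric on $\mc D$. The Carnot-Carath\'eodory distance $d$ is assumed to be complete, and $m$ is a smooth positive measure. Geodesics are minimizing and are parametrized by $[0,1]$ with constant speed. By the Jacobian of a map we mean the absolute value of its Jacobian determinant with respect to $m$.

\begin{defi}\label{sym}
We say that $M$ has \emph{transverse symmetries} if a Lie group $G$ acts smoothly on $M$, preserving $\mc D$, its metric and $m$, in such a way that
\[
\mc D_x+T_x(Gx)=T_xM\qquad\text{for all }x\in M.
\]
\end{defi}

The term is borrowed from \cite{BG}, where it refers to a different set of assumptions. Every transitive action is transverse. Thus Definition \ref{sym} covers all left-invariant structures on connected Lie groups with left Haar measure, and in particular all Carnot groups.

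Let $e^{s\vec H}$ be the sub-Riemannian Hamiltonian flow on $T^*M$, and let $E_s(\xi)\in M$ be the base point of $e^{s\vec H}\xi$.

\begin{defi}\label{df}\mbox{}
\begin{enumerate}
\item A covector $\xi\in T_x^*M$ is \emph{regular} if it is a regular point of the restriction of $E_1$ to $T_x^*M$.
\item A pair $(x,y)$ is \emph{smooth} if there is exactly one geodesic from $x$ to $y$, and this geodesic is $s\mapsto E_s(\xi)$ with $\xi$ regular. The set $\Sigma$ of smooth pairs is open and dense in $M\times M$, and on it $Z_t$ is a smooth single-valued map (see Section \ref{sec3}).
\item For $(x,y)\in\Sigma$, the number $\beta_t(x,y)$ is the Jacobian of $Z_t(x,\cdot)$ at $y$. For other pairs it is the lower limit of $\beta_t$ along $\Sigma$. Finally, $\beta_t(A,B)=\inf_{A\times B}\beta_t$.
\end{enumerate}
\end{defi}

The function $\beta_t$ is lower semicontinuous. On $\Sigma$ it agrees with the coefficient of \cite{BR}. Off $\Sigma$ a different convention is used there, but for open sets $A,B$ our $\beta_t(A,B)$ is simply the infimum over the smooth pairs in $A\times B$. We put $\infty\cdot0=0$.

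\begin{thm}\label{main}
Suppose that $M$ has transverse symmetries. Then \eqref{BM} holds for all non-empty compact sets $A,B\subset M$ and all $t\in(0,1)$.
\end{thm}

Example \ref{ex2} shows that the inequality is sharp. Our second result extends the equivalence of Barilari and Rizzi.

\begin{thm}\label{equiv}
Suppose that $M$ has transverse symmetries and let $N>0$. The following are equivalent.
\begin{itemize}
\item[(a)] $\beta_t(x,y)\ge t^N$ for all $(x,y)\in\Sigma$ and $t\in(0,1)$.
\item[(b)] The measure contraction property \eqref{MCP} holds.
\item[(c)] Inequality \eqref{BMN} holds for all non-empty compact $A,B\subset M$ and $t\in(0,1)$.
\end{itemize}
\end{thm}

Condition (a) concerns only an open dense set, which is not assumed to have full measure. So even the implication from (a) to (b) dispenses with the Sard-type hypothesis under which it is usually proved, see \cite{Riz} and \cite{NZ}.

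In step two we obtain the pointwise form of \eqref{BM}.

\begin{thm}\label{interp}
Let $M$ be a Carnot group of step two and let $\mu_0=\rho_0m$, $\mu_1=\rho_1m$ be compactly supported probability measures. Let $\Pi$ be the optimal geodesic plan from $\mu_0$ to $\mu_1$ for the cost $d^2$, and let $\rho_t$ be the density of its marginal at time $t\in(0,1)$. Then for $\Pi$-almost every geodesic $\gamma$ we have
\begin{equation}\label{point}
\rho_t(\gamma_t)^{-1/n}\ge\beta_{1-t}(\gamma_1,\gamma_0)^{1/n}\rho_0(\gamma_0)^{-1/n}+\beta_t(\gamma_0,\gamma_1)^{1/n}\rho_1(\gamma_1)^{-1/n}.
\end{equation}
\end{thm}

Let us describe the method. We allow the mass to jump, at a high price, by a symmetry close to the identity. This makes the cost semiconcave, while the rest of the motion still follows exact sub-Riemannian geodesics. The jump produces \emph{two} intermediate measures, one just before it and one just after it. We do not prove the interpolation inequality for either of them. Instead we prove an inequality that involves both.

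To use it we take an idea of Livshyts, Marsiglietti, Nayar and Zvavitch \cite{LMNZ}. They prove a Pr\'ekopa-Leindler inequality whose exponent $p$ is independent of the weight in the Minkowski combination, and they optimize over $p$ only at the end. For fixed $p$ our inequality bounds the average of the two entropies with weights $p$ and $1-p$. This bound survives the limit in which the two measures merge.

The use of the Jacobian equation together with Minkowski's determinant inequality follows \cite{CMS} and \cite{BR}. Riemannian approximation was used for the Heisenberg groups in \cite{BKS1}, and comparing Hessians at two nearby points is the doubling of variables of viscosity theory \cite{CIL}. An inequality with two different denominators, like \eqref{two} below, appears for product sets in non-unimodular groups in \cite{JTZ}.

In Section \ref{sec2} we reduce Theorems \ref{main} and \ref{equiv} to an entropy inequality, which is proved in Section \ref{sec3}. Section \ref{sec4} contains the proof of Theorem \ref{interp} and other applications. Examples and remaining questions are collected in Section \ref{sec5}.

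\section{Proof of Theorems \ref{main} and \ref{equiv}}\label{sec2}

In this section and the next, $M$ has transverse symmetries and $t\in(0,1)$ is fixed. We call a pair of numbers $b_0,b_1\in[0,\infty)$ \emph{admissible} for compact sets $A,B$ if
\begin{equation}\label{adm}
\beta_{1-t}(y,x)\ge b_0\qquad\text{and}\qquad\beta_t(x,y)\ge b_1
\end{equation}
for all smooth pairs $(x,y)$ in some neighbourhood of $A\times B$. For $p\in(0,1)$ we put
\[
\Lambda_p=\left(\frac{b_0}{p^n}\right)^{p}\left(\frac{b_1}{(1-p)^n}\right)^{1-p},
\]
and we let $\Lambda_0=b_1$, $\Lambda_1=b_0$. If $b_0+b_1>0$ and $\alpha_0,\alpha_1>0$, then
\begin{equation}\label{opt}
\Lambda_p\,\alpha_0^p\alpha_1^{1-p}=\left((b_0\alpha_0)^{1/n}+(b_1\alpha_1)^{1/n}\right)^n
\quad\text{for}\quad
p=\frac{(b_0\alpha_0)^{1/n}}{(b_0\alpha_0)^{1/n}+(b_1\alpha_1)^{1/n}}.
\end{equation}

For a compactly supported probability measure $\mu=\rho m$ let $\Ent(\mu)=\int\rho\log\rho\dd m$, and let $\Ent(\mu)=\infty$ if $\mu$ has no density. Everything will follow from the next statement.

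\begin{prop}\label{ent}
Let $b_0,b_1$ be admissible for $A,B$, and let $p\in[0,1]$ satisfy $\Lambda_p>0$. Let $\mu_0,\mu_1$ be probability measures of finite entropy on $A$ and $B$, respectively. Then there is a probability measure $\omega$ on $\{(x,z,y):z\in Z_t(x,y)\}$ whose $(x,y)$-marginal is an optimal coupling of $\mu_0,\mu_1$ for the cost $d^2$, and whose $z$-marginal $\nu$ satisfies
\[
\Ent(\nu)\le p\Ent(\mu_0)+(1-p)\Ent(\mu_1)-\log\Lambda_p .
\]
\end{prop}

It has the following functional form, which is the counterpart of \cite[Proposition 2]{LMNZ}.

\begin{lem}\label{PL}
Let $A,B,b_0,b_1,p$ be as in Proposition \ref{ent}. Let $f_0,f_1,h$ be non-negative Borel functions, where $f_0,f_1$ have positive integrals and vanish outside $A$ and $B$, respectively. Assume that $h(z)\ge f_0(x)^pf_1(y)^{1-p}$ whenever $f_0(x)f_1(y)>0$ and $z\in Z_t(x,y)$. Then
\[
\int h\dd m\ge\Lambda_p\left(\int f_0\dd m\right)^p\left(\int f_1\dd m\right)^{1-p}.
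\]
\end{lem}

We begin by deducing the two theorems from this lemma.

\begin{proof}[Proof of Theorem \ref{main}]
Choose $b_0$ to be zero or smaller than $\beta_{1-t}(B,A)$, and $b_1$ to be zero or smaller than $\beta_t(A,B)$. It suffices to prove \eqref{BM} with the coefficients $b_0,b_1$, and we may assume $b_0+b_1>0$.

By lower semicontinuity, $b_0,b_1$ are admissible for the closed $\delta$-neighbourhoods $A_\delta,B_\delta$ when $\delta$ is small. These sets are compact and have positive measure. Apply Lemma \ref{PL} to the indicators of $A_\delta$, $B_\delta$ and $Z_t(A_\delta,B_\delta)$, with $p$ given by \eqref{opt} for $\alpha_0=m(A_\delta)$, $\alpha_1=m(B_\delta)$. We get
\[
m(Z_t(A_\delta,B_\delta))^{1/n}\ge(b_0m(A))^{1/n}+(b_1m(B))^{1/n}.
\]
As $\delta\downarrow0$, the compact sets $Z_t(A_\delta,B_\delta)$ decrease to $Z_t(A,B)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equiv}]
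If (a) holds, then $\beta_t\ge t^N$ everywhere, and Theorem \ref{main} gives (c). Taking $A=\{x\}$ in (c) gives (b). Assume (b), let $(x,y)\in\Sigma$, and let $B$ be a small closed ball around $y$. By the area formula,
\[
t^Nm(B)\le m(Z_t(x,B))\le\int_B\beta_t(x,\cdot)\dd m .
\]
Since $\beta_t$ is continuous on $\Sigma$, shrinking $B$ gives (a).
\end{proof}

Next we derive the lemma from the proposition.

\begin{proof}[Proof of Lemma \ref{PL}]
By monotone convergence we may assume that $f_0,f_1$ are bounded. Let $\mu_i=f_im/\int f_i\dd m$, so that $\int\log f_i\dd\mu_i-\Ent(\mu_i)=\log\int f_i\dd m$. Take $\omega$ and $\nu$ from Proposition \ref{ent}. Jensen's inequality and the assumption on $h$, integrated against $\omega$, give
\[
\log\int h\dd m\ge\int\log h\dd\nu-\Ent(\nu)\ge p\int\log f_0\dd\mu_0+(1-p)\int\log f_1\dd\mu_1-\Ent(\nu).
\]
It remains to insert the bound for $\Ent(\nu)$.
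\end{proof}

\section{Proof of Proposition \ref{ent}}\label{sec3}

We need two standard facts.

\medskip
\noindent\textbf{Lagrange multiplier rule}, \cite[Lemma 2.15]{R}: If $\theta$ is differentiable at $x$ and $\theta+\frac12d^2(\cdot,y)$ has a local minimum at $x$, then there is exactly one geodesic from $x$ to $y$, namely $s\mapsto E_s(d\theta(x))$.

\medskip
\noindent\textbf{Smooth pairs}, \cite{A}, \cite[Chapter 11]{ABB}: The set $\Sigma$ is symmetric, open and dense, and $d^2$ is smooth on it. For $(x,y)\in\Sigma$ the initial covector of the geodesic is $-\frac12d_xd^2(x,y)$, and the mixed second derivative of $d^2$ is non-degenerate.

\medskip
In particular regular covectors exist. Since $E_1$ is analytic and $T^*M$ is connected, \emph{regular covectors form an open dense subset of $T^*M$}.

Put
\[
c_0(x,z)=\frac{d^2(x,z)}{2t},\qquad c_1(z,y)=\frac{d^2(z,y)}{2(1-t)}.
\]
Since $G$ acts by isometries, for $g\in G$ we have
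\begin{equation}\label{chain}
c_0(x,z)+c_1(gz,y)=c_0(gx,gz)+c_1(gz,y)\ge\tfrac12d^2(gx,y),
\end{equation}
with equality if and only if $gz\in Z_t(gx,y)$.

We now introduce the regularized cost. Fix a smooth function $k:G\to[0,1]$ with $k(g^{-1})=k(g)$ which vanishes only at the identity $e$, has positive definite Hessian there, and equals $1$ outside a compact set. For $\e>0$ let
\begin{equation}\label{cost}
C(x,y)=\inf_{g\in G}\left\{\frac{k(g)}{\e}+\frac12d^2(gx,y)\right\}.
\end{equation}

Let $\mathfrak g$ be the Lie algebra of $G$. For $g\in G$ and $\xi\in T_x^*M$ define $\kappa(g),\sigma(\xi)\in\mathfrak g^*$ by
\[
\langle\kappa(g),\zeta\rangle=\frac{\mathrm d}{\mathrm ds}k(g\exp s\zeta)\Big|_{s=0},\qquad
\langle\sigma(\xi),\zeta\rangle=\Big\langle\xi,\frac{\mathrm d}{\mathrm ds}(\exp s\zeta)x\Big|_{s=0}\Big\rangle .
\]
The map $\kappa$ is a diffeomorphism from a symmetric open neighbourhood $O$ of $e$ onto an open set. Comparison with $g=e$ shows that only those $g$ with $k(g)\le\e d^2(x,y)/2$ matter in \eqref{cost}. Hence, on a given compact set of pairs and for small $\e$, the function $C$ is continuous, the infimum is attained, and all minimizers lie in $O$. As $\e\to0$, the minimizers tend to $e$ and $C$ tends to $d^2/2$, both uniformly.

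On the open set $\mc W=\{\xi\in T^*M:\e\sigma(\xi)\in\kappa(O)\}$ we define smooth maps
\[
g(\xi)=(\kappa|_O)^{-1}(\e\sigma(\xi)),\qquad P'(\xi)=E_t(\xi),\qquad P''(\xi)=g(\xi)E_t(\xi),\qquad P(\xi)=g(\xi)E_1(\xi).
\]
One should think of $P'$ and $P''$ as the positions before and after the jump, and of $P$ as the final position. For a function $f$ on an open subset of $M$ and $y\in M$, write
\[
F_{f,y}(x,g)=f(x)+\frac{k(g)}\e+\frac12d^2(gx,y).
\]

\begin{lem}\label{first}
Suppose that $(x,g)$ is a local minimizer of $F_{f,y}$, that $g\in O$, and that $f$ is differentiable at $x$. Then $\xi=df(x)$ belongs to $\mc W$, $g=g(\xi)$, and the only geodesic from $gx$ to $y$ is $s\mapsto gE_s(\xi)$. In particular $y=P(\xi)$.
\end{lem}

\begin{proof}
The point $gx$ does not change along the curve $s\mapsto((\exp s\zeta)x,\,g\exp(-s\zeta))$. Differentiating $F_{f,y}$ along it gives $\sigma(\xi)=\kappa(g)/\e$. Next keep $g$ fixed and apply the multiplier rule to $\theta=f\circ g^{-1}$ at $gx$. The claim follows because the action of $G$ commutes with the Hamiltonian flow.
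\end{proof}

The next lemma is the only place where transversality is used.

\begin{lem}\label{semi}
Let $K\subset M$ be compact and let $\e$ be small. For all $x,y\in K$ there is a smooth function $\theta$, defined near $x$, such that $\theta\ge C(\cdot,y)$ and $\theta(x)=C(x,y)$. In a fixed finite family of charts, the size of its domain and its $C^2$ norm are controlled independently of $x$ and $y$.
\end{lem}

\begin{proof}
When $M=G$ acts on itself, one can take $\theta(w)=k(gxw^{-1})/\e+\frac12d^2(gx,y)$, where $g$ is a minimizer in \eqref{cost}.

In general we argue as in \cite{CR}. Let $\End_y(u)$ be the end-point map from $y$ for a finite generating family of vector fields, with controls $u\in L^2$. Then
\[
C(x,y)=\min\left\{k(g)/\e+\tfrac12\|u\|_{L^2}^2:\ g^{-1}\End_y(u)=x\right\}.
\]
The triples $(y,g,u)$ that realize this minimum for some $x,y\in K$ form a compact subset of $M\times G\times L^2$. Indeed, the end-point map is weakly continuous in $u$ and $C$ is continuous. So a weak limit of minimizers is a minimizer, the norms of the controls converge, and the convergence is strong.

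The image of the differential of $\End_y$ always contains $\mc D$ at the end-point \cite[Chapter 1]{R}. By Definition \ref{sym}, the smooth map $(g,u)\mapsto g^{-1}\End_y(u)$ is therefore a submersion. The implicit function theorem with parameters gives a smooth local right inverse through each minimizing triple, with bounds that are locally uniform, hence uniform by compactness. We obtain $\theta$ by composing this right inverse with $k(g)/\e+\frac12\|u\|^2_{L^2}$.
\end{proof}

We come to the Jacobian estimate. The geodesic in it is allowed to be abnormal.

\begin{lem}\label{jac}
Let $f$ be smooth near $x_0$ and let $(x_0,g_0)$, with $g_0\in O$, be a strict local minimizer of $F_{f,y_0}$. Denote by $J',J'',J$ the Jacobians at $x_0$ of $P'\circ df$, $P''\circ df$, $P\circ df$. Assume that $J>0$ and that \eqref{adm} holds for all smooth pairs near $(g_0x_0,y_0)$. Then for every $p\in[0,1]$,
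\begin{equation}\label{jacp}
(J')^p\,(J''/J)^{1-p}\ge\Lambda_p .
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: all nearby covectors give minimizers.} In a chart around $x_0$ put $f_\eta(x)=f(x)+\langle\eta,x\rangle$ for $\eta\in\mb R^n$. Then $(x,\eta)\mapsto df_\eta(x)$ parametrizes a neighbourhood of $df(x_0)$ in $T^*M$. Since $J>0$, the map $(x,\eta)\mapsto(P(df_\eta(x)),\eta)$ is injective near $(x_0,0)$.

Let $\mc N\subset M\times O$ be a compact neighbourhood of $(x_0,g_0)$ on which this point is the only minimizer of $F_{f,y_0}$. Take $(x,\eta)$ close to $(x_0,0)$ and set $\xi=df_\eta(x)$, $y=P(\xi)$. Every minimizer $(x^*,g^*)$ of $F_{f_\eta,y}$ on $\mc N$ is close to $(x_0,g_0)$, so it is an interior point. Lemma \ref{first} gives $P(df_\eta(x^*))=y$, and hence $x^*=x$ and $g^*=g(\xi)$. Thus $(x,g(\xi))$ minimizes $F_{f_\eta,y}$ on $\mc N$, and $s\mapsto g(\xi)E_s(\xi)$ is the only geodesic from $g(\xi)x$ to $y$.

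\smallskip
\emph{Step 2: reduction to smooth pairs.} The three Jacobians for $f_\eta$ at $x$ depend continuously on $(x,\eta)$. So it suffices to prove \eqref{jacp} for a dense set of $(x,\eta)$ near $(x_0,0)$. We use those for which $\xi$, $t\xi$ and $(1-t)e^{t\vec H}\xi$ are all regular. Fix such a pair, and rename $f_\eta$ and $x$ as $f$ and $x_0$.

For $x$ near $x_0$ let $g(x),z'(x),z''(x),y(x)$ be the values of $g,P',P'',P$ at $df(x)$. Their values at $x_0$ are denoted by $g_0,z_0',z_0'',y_0$. A piece of a unique geodesic is the unique geodesic between its own end-points. Hence the pairs
\[
(g_0x_0,y_0),\qquad(x_0,z_0'),\qquad(z_0'',y_0)
\]
are smooth. Let $Q'$ and $Q''$ be the mixed second derivatives of $c_0$ at $(x_0,z'_0)$ and of $c_1$ at $(z_0'',y_0)$. Both are non-degenerate. Consider
\[
\Phi_y(x,z,g)=f(x)+c_0(x,z)+\frac{k(g)}\e+c_1(gz,y),
\]
which is smooth in all four variables near the point in question. By Step 1 and \eqref{chain}, for all $x$ near $x_0$,
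\begin{equation}\label{min}
\Phi_{y(x)}(x,z'(x),g(x))\le\Phi_{y(x)}(\tilde x,z,g)\qquad\text{for all }(\tilde x,g)\in\mc N,\ z\in M .
\end{equation}

\smallskip
\emph{Step 3: $z'$ and $z''$ are local diffeomorphisms.} The Hessian of $\Phi_{y_0}$ at $(x_0,z_0',g_0)$ is positive semidefinite. So a vector on which its quadratic form vanishes lies in its kernel. Take $\dot x\ne0$ in $T_{x_0}M$, and let dots denote derivatives in this direction.

Suppose that $\dot z'=0$. Differentiating $df(x)+d_xc_0(x,z'(x))=0$ shows that the quadratic form vanishes on $(\dot x,0,0)$. This vector then lies in the kernel. Pairing it with vectors of the form $(0,v,0)$ gives $Q'\dot x=0$, a contradiction.

Suppose that $\dot z''=0$, and put $X=(\dot x,\dot z',\dot g)$. By \eqref{min}, the point $(x,z'(x),g(x))$ is critical for $\Phi_{y(x)}$. Differentiating this condition gives
\[
\Hess\Phi_{y_0}(X,Y)=-\langle Q''\dot y,\,LY\rangle\qquad\text{for all }Y,
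\]
where $L$ is the differential of the submersion $(x,z,g)\mapsto gz$. Since $LX=\dot z''=0$, the quadratic form vanishes on $X$. Hence $X$ lies in the kernel and $Q''\dot y=0$, which contradicts $J>0$.

\smallskip
\emph{Step 4: comparison of Hessians.} By Step 3 we can define smooth functions $u'$ near $z_0'$ and $u''$ near $z_0''$ by
\[
u'(z'(x))=f(x)+c_0(x,z'(x)),\qquad u''(z''(x))=u'(z'(x))+k(g(x))/\e .
\]
They have three properties, valid for $x$ near $x_0$.
\begin{itemize}
\item[(i)] The function $c_0(x,\cdot)-u'$ has a local minimum at $z'(x)$. Indeed, \eqref{min} at a nearby point $\tilde x$, with the competitor $(x,z'(\tilde x),g(\tilde x))$, gives $u'(z'(\tilde x))\le f(x)+c_0(x,z'(\tilde x))$.
\item[(ii)] The function $u''+c_1(\cdot,y(x))$ has a local minimum at $z''(x)$. This is \eqref{min} with the competitor $(\tilde x,z'(\tilde x),g(\tilde x))$.
\item[(iii)] The function $u'\circ g_0^{-1}-u''$ has a local minimum at $z_0''$. Indeed, write a point $w$ near $z_0''$ as $w=z''(x)=g_0z'(\tilde x)$. Then \eqref{min} with the competitor $(\tilde x,z'(\tilde x),g_0)$ gives $u''(w)\le u'(g_0^{-1}w)+k(g_0)/\e$, with equality at $w=z_0''$.
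\end{itemize}
Now split
\[
c_0(g_0x_0,w)+c_1(w,y_0)=\big[c_0(x_0,\cdot)-u'\big](g_0^{-1}w)+\big[u'(g_0^{-1}w)-u''(w)\big]+\big[u''(w)+c_1(w,y_0)\big].
\]
Each of the three terms has a local minimum at $w=z_0''$. Let $S$ be the Hessian of the left-hand side at this point, and let $S'$ and $S''$ be the Hessians of the first and the last term. Then $S',S''\ge0$ and $S\ge S'+S''$.

We compute all determinants in bases of unit $m$-volume, and recall that $g_0$ preserves $m$ and $c_0$. Differentiating in $x$ the first-order conditions from (i) and (ii) gives
\[
J'\det S'=|\det Q'|,\qquad J''\det S''=J\,|\det Q''| .
\]
For $(\bar x,\bar y)$ near $(g_0x_0,y_0)$, the point $Z_t(\bar x,\bar y)=Z_{1-t}(\bar y,\bar x)$ is critical for $c_0(\bar x,\cdot)+c_1(\cdot,\bar y)$. Differentiating this condition in $\bar x$ and in $\bar y$ gives
\[
\beta_{1-t}(y_0,g_0x_0)\det S=|\det Q'|,\qquad\beta_t(g_0x_0,y_0)\det S=|\det Q''| .
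\]
By \eqref{adm} and Minkowski's determinant inequality,
\begin{equation}\label{two}
\left(\frac{b_0}{J'}\right)^{1/n}+\left(\frac{b_1J}{J''}\right)^{1/n}\le\frac{(\det S')^{1/n}+(\det S'')^{1/n}}{(\det S)^{1/n}}\le1 .
\end{equation}
For $p=0$ and $p=1$, inequality \eqref{jacp} follows by dropping one term. For $p\in(0,1)$ it follows from the inequality between means, in the form $a+b\ge(a/p)^p(b/(1-p))^{1-p}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ent}]
Write $\mu_i=\rho_im$ and let $K$ be a compact neighbourhood of $A\cup B$. Take $\e$ so small that the remarks after \eqref{cost} and Lemma \ref{semi} apply on $K$. We also require that \eqref{adm} hold near $(gx,y)$ whenever $(x,y)\in A\times B$ and $g$ is a minimizer in \eqref{cost}.

Let $q$ be an optimal coupling of $\mu_0,\mu_1$ for the cost $C$. Kantorovich duality \cite[Theorem 5.10]{V} gives continuous functions on $K$ such that
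\[
\vp(x)=\max_{y\in B}\{\psi(y)-C(x,y)\},\qquad\psi(y)=\min_{x\in A}\{\vp(x)+C(x,y)\},
\]
and $\psi(y)-\vp(x)=C(x,y)$ for $q$-almost all $(x,y)$. The cost $C$ is symmetric. So Lemma \ref{semi} shows that $\vp$ and $-\psi$ are locally semiconvex in the interior of $K$. By Alexandrov's theorem they have second-order Taylor expansions almost everywhere, and $d\vp$ is almost everywhere approximately differentiable, with derivative given by that expansion.

Call $(x,g,y)\in A\times G\times B$ \emph{calibrated} if $F_{\vp,y}(x,g)=\psi(y)$. In that case $g\in O$ and $(x,g)$ minimizes $F_{\vp,y}$. If $\vp$ is differentiable at $x$, Lemma \ref{first} shows that $g$ and $y$ are determined by $x$. Likewise $(y,g^{-1})$ minimizes $F_{-\psi,x}$, so $x$ is determined by $y$ if $\psi$ is differentiable at $y$. Consequently there is a Borel set $A_0$ of full $\mu_0$-measure on which the maps
\[
T=P\circ d\vp,\qquad T'=P'\circ d\vp,\qquad T''=P''\circ d\vp
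\]
are defined and $T$ is injective. For $x\in A_0$ the only calibrated triple starting at $x$ is $(x,g(d\vp(x)),T(x))$, and $q$ is the law of $(x,T(x))$ under $\mu_0$.

The maps $T'$ and $T''$ are also injective on $A_0$. To see this, note that by \eqref{chain} every chain $x\to z\to gz\to y$ with $x\in A$, $y\in B$ satisfies
\[
\psi(y)-\vp(x)\le c_0(x,z)+k(g)/\e+c_1(gz,y),
\]
and equality forces $(x,g,y)$ to be calibrated. Equality holds for the chain $x\to T'(x)\to T''(x)\to T(x)$. Suppose that the chains starting at $x_1,x_2\in A_0$ have the same second point, or the same third point. Exchange their tails at that point. The sum of the left-hand sides and the sum of the right-hand sides do not change, so equality holds for both new chains. Hence $T(x_1)=T(x_2)$, and $x_1=x_2$.

We use the change of variables theorem \cite[Theorem 11.1]{V}. It says that an injective, almost everywhere approximately differentiable map $R$ sends $\mu_0$ to an absolutely continuous measure if and only if its Jacobian $J_R$ is positive $\mu_0$-almost everywhere. In that case the density of the image at $R(x)$ is $\rho_0(x)/J_R(x)$. In particular
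\[
J_T(x)=\rho_0(x)/\rho_1(T(x))>0\qquad\text{for $\mu_0$-almost every }x.
\]

Fix such a point $x_0\in A_0$ at which $\vp$ has a second-order expansion. In a chart, let $f$ be the Taylor polynomial of $\vp$ plus $\delta|x-x_0|^2$, where $\delta>0$. Then $f>\vp$ in a punctured neighbourhood of $x_0$. Since the calibrated triple at $x_0$ is unique, $(x_0,g(d\vp(x_0)))$ is a strict local minimizer of $F_{f,T(x_0)}$. As $\delta\to0$, the Jacobians $J',J'',J$ of Lemma \ref{jac} tend to $J_{T'},J_{T''},J_T$ at $x_0$. The lemma therefore applies for small $\delta$, and in the limit we get
\begin{equation}\label{ae}
J_{T'}^{\,p}\,(J_{T''}/J_T)^{1-p}\ge\Lambda_p\qquad\mu_0\text{-almost everywhere}.
\end{equation}

Let $\nu'_\e$ and $\nu''_\e$ be the images of $\mu_0$ under $T'$ and $T''$. Assume first that $0<p<1$. Since $\Lambda_p>0$, both measures have densities, say $\rho'$ and $\rho''$, and \eqref{ae} becomes
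\[
\rho'(T'(x))^p\,\rho''(T''(x))^{1-p}\le\Lambda_p^{-1}\rho_0(x)^p\rho_1(T(x))^{1-p}.
\]
Take logarithms and integrate against $\mu_0$. The negative parts are integrable because all supports are compact. We obtain
\begin{equation}\label{twoent}
p\Ent(\nu'_\e)+(1-p)\Ent(\nu''_\e)\le p\Ent(\mu_0)+(1-p)\Ent(\mu_1)-\log\Lambda_p .
\end{equation}
For $p\in\{0,1\}$ the same argument applies, with the term of weight zero omitted.

Finally let $\e\to0$. The laws of $(x,T'(x),T(x))$ under $\mu_0$ are supported in a fixed compact set, so along a subsequence they converge weakly to some $\omega$. The elements $g=g(d\vp(x))$ tend to $e$ uniformly, and $T''(x)=gT'(x)\in Z_t(gx,T(x))$. Hence $z\in Z_t(x,y)$ on the support of $\omega$, and both $\nu'_\e$ and $\nu''_\e$ converge to its $z$-marginal $\nu$. The $(x,y)$-marginal of $\omega$ is optimal for $d^2$ because $C\to d^2/2$ uniformly. By weak lower semicontinuity of the entropy, the lower limit of the left-hand side of \eqref{twoent} is at least $\Ent(\nu)$.
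\end{proof}

\section{Applications}\label{sec4}

In this section $M$ is a Carnot group of step two with Haar measure $m$. By \cite{BaR} it satisfies $\mathrm{MCP}(0,N)$ for some finite $N$. From now on $N$ is the smallest such number, called the curvature exponent. It is at least $n$, see \cite{Riz}. Theorem \ref{equiv} has the following immediate consequence.

\begin{cor}\label{step2}
Every Carnot group of step two satisfies \eqref{BMN} with $N$ equal to its curvature exponent, and with no smaller $N$.
\end{cor}

In step two every geodesic is normal \cite[Chapter 12]{ABB}, hence analytic, so geodesics do not branch. By a theorem of Cavalletti and Mondino \cite{CM}, in a non-branching space with the measure contraction property the optimal geodesic plan from an absolutely continuous measure is unique. Moreover, it is induced by a map, and its marginals at times $t<1$ are absolutely continuous. Thus $\Pi$ and $\rho_t$ in Theorem \ref{interp} are well defined.

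\begin{proof}[Proof of Theorem \ref{interp}]
There is a Borel set of full $\Pi$-measure on which $\gamma\mapsto\gamma_s$ is injective for $s=0,t,1$. For $s=0,1$ this follows from the result just quoted, and for $s=t$ from non-branching \cite[Theorem 7.30]{V}.

Suppose that \eqref{point} fails on a set of positive measure. The function $\beta_t$ is positive and lower semicontinuous. By choosing among countably many balls and rational numbers, we find closed balls $A,B$, an admissible pair $b_0,b_1>0$, numbers $\alpha,\alpha_0,\alpha_1>0$ with
\begin{equation}\label{contr}
\alpha^{1/n}<(b_0\alpha_0)^{1/n}+(b_1\alpha_1)^{1/n},
\end{equation}
and a Borel set $\Gamma$ of geodesics, of measure $w=\Pi(\Gamma)>0$, on which
\[
\gamma_0\in A,\quad\gamma_1\in B,\quad\rho_0(\gamma_0)\le1/\alpha_0,\quad\rho_1(\gamma_1)\le1/\alpha_1,\quad\rho_t(\gamma_t)\ge1/\alpha .
\]
Let $\tilde\mu_s$ be the marginals of $w^{-1}\Pi|_\Gamma$. By injectivity, for $s=0,t,1$ the density of $\tilde\mu_s$ equals $\rho_s/w$ almost everywhere with respect to $\tilde\mu_s$. Therefore
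\[
\Ent(\tilde\mu_0)\le-\log(w\alpha_0),\qquad\Ent(\tilde\mu_1)\le-\log(w\alpha_1),\qquad\Ent(\tilde\mu_t)\ge-\log(w\alpha).
\]
Apply Proposition \ref{ent} to $\tilde\mu_0,\tilde\mu_1$, with $p$ from \eqref{opt}. The measure $\omega$ lifts to an optimal geodesic plan, and $w^{-1}\Pi|_\Gamma$ is the only such plan. Hence $\nu=\tilde\mu_t$, and we get $\alpha\ge\Lambda_p\alpha_0^p\alpha_1^{1-p}$. By \eqref{opt} this contradicts \eqref{contr}.
\end{proof}

Since $\beta_t\ge t^N$ and $a^{N/n}+b^{N/n}\ge2^{1-N/n}(a+b)^{N/n}$, inequality \eqref{point} implies
\[
\rho_t(\gamma_t)^{-1/N}\ge2^{-(N-n)/N}\left((1-t)\rho_0(\gamma_0)^{-1/N}+t\rho_1(\gamma_1)^{-1/N}\right).
\]
This is the quasi curvature-dimension condition $\mathrm{QCD}(Q,0,N)$ of E.~Milman \cite{Mi}, with $Q=2^{N-n}$. Milman proved that on a space with unique optimal maps and the measure contraction property, this condition implies the Euclidean Poincar\'e inequality for bounded sets with the loss of a factor $Q$, the gradient being integrated over the union of geodesics. His applications to ideal and corank one groups thus extend to all groups of step two.

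\begin{cor}\label{poinc}
Every Carnot group of step two satisfies $\mathrm{QCD}(2^{N-n},0,N)$. Consequently, if $\Omega$ is a compact set of diameter at most $R$ and $f$ is a locally Lipschitz function with $\int_\Omega f\dd m=0$, then
\[
\int_\Omega f^2\dd m\le2^{N-n}\frac{R^2}{\pi^2}\int_{\mathrm{geo}(\Omega)}|\nabla f|^2\dd m .
\]
Here $\mathrm{geo}(\Omega)$ is the union of all geodesics with end-points in $\Omega$, and $|\nabla f|$ is the local Lipschitz constant of $f$.
\end{cor}

\section{Examples and open problems}\label{sec5}

The first example shows that abnormal geodesics cannot be discarded as a null set.

\begin{ex}\label{ex1}
Let $M=\mb R^r\oplus\Lambda^2\mb R^r$ be the free Carnot group of step two, with $r\ge3$, and let $v\in\mb R^r$ be non-zero. The map $x\mapsto x\exp(v)$ moves every point by the distance $|v|$, and it projects to the translation by $v$ in $\mb R^r$. The projection is $1$-Lipschitz and translations are optimal. So this map is an optimal transport from any compactly supported measure to its image. Every geodesic $s\mapsto x\exp(sv)$ is abnormal, because there is a non-zero functional on $\Lambda^2\mb R^r$ that vanishes on $v\wedge\mb R^r$.
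\end{ex}

The second example shows that Theorem \ref{main} is sharp for every ratio of the two terms on the right-hand side.

\begin{ex}\label{ex2}
Let $(x,y)$ be a smooth pair at which both coefficients are positive. In charts,
\[
Z_t(x+a,y+b)=z+L_0a+L_1b+O(|a|^2+|b|^2)
\]
with invertible $L_0,L_1$. Let $\mb B$ be the Euclidean unit ball, fix $r_0,r_1>0$, and take $A=x+\delta r_0L_0^{-1}\mb B$ and $B=y+\delta r_1L_1^{-1}\mb B$. Then $Z_t(A,B)\subset z+(\delta(r_0+r_1)+O(\delta^2))\mb B$. Hence the ratio of the two sides of \eqref{BM} tends to $1$ as $\delta\to0$.
\end{ex}

\begin{rem}
In higher step the measure contraction property may fail, as it does for the Engel group \cite{BoR}. Theorem \ref{main} still holds in such groups, and Theorem \ref{equiv} shows that the failure is always visible on smooth pairs.
\end{rem}

Our proof needs the symmetries in order to turn a path with a jump into an exact geodesic. It therefore leaves the problem of \cite{BR} open for non-ideal manifolds without transverse symmetries.

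\begin{que*}\mbox{}
\begin{itemize}
\item Does Theorem \ref{main} hold on every complete sub-Riemannian manifold? Does it hold at least in step two?
\item Is every Carnot group with the measure contraction property essentially non-branching? If so, the proof of Theorem \ref{interp} applies to all such groups.
\end{itemize}
\end{que*}

\end{document}
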